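\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Lasso Regression under Multicollinearity: Coordinate Descent and Gibbs Sampling via Random Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coordinate descent is the standard way to compute the lasso, and it slows down when the predictors are strongly correlated. If the $p$ coordinates are visited in a fixed order, it can need of order $p^2$ times as many passes as when they are sampled independently. A popular compromise draws a fresh random permutation for each pass. Whether this compromise inherits the guarantees of independent sampling has been a long-standing question, even for least squares. We show that (1)~for every smooth convex objective, one shuffled pass achieves in expectation at least half the decrease of an exact proximal point step, and (2)~for the lasso with any design, shuffling attains the classical rates of independent sampling, up to a universal constant and an additive logarithmic term. Neither bound involves the largest eigenvalue of the correlation matrix. We also show that (3)~no such theorem holds for a general smooth loss with separable constraints, where shuffling can be slower by a factor of order $p^{1/6}$. The first result implies that, for every target distribution, the random-permutation and random-scan Gibbs samplers have the same relaxation time up to a universal factor. As an application we determine, up to a universal factor, the relaxation time of the shuffled coordinatewise sampler for the Bayesian lasso, for every design and response.
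\end{abstract}

\section{Introduction}

The lasso (Tibshirani, 1996) is usually computed by optimizing one coefficient at a time (Friedman et al., 2007). A pass through the coefficients is cheap, but the number of passes can be enormous when the predictors are correlated. Rajaratnam et al.\ (2016) documented this on equicorrelated designs, where they observed hundreds of thousands of passes. They proposed instead the SLOG algorithm, a zero-variance limit of the Gibbs sampler of Park and Casella (2008), which solves a linear system at each iteration. Their work raises a basic question: how much of the cost of multicollinearity belongs to coordinatewise methods as such, and how much to the order in which the coordinates are visited?

Two orders are well understood. Let $\mu$ be the smallest eigenvalue of the correlation matrix of the predictors. If coordinates are sampled independently, of order $1/\mu$ passes suffice for each digit of accuracy (Nesterov, 2012; Richt\'arik and Tak\'a\v{c}, 2014). If they are visited cyclically, of order $p^2/\mu$ passes can be necessary, and the example that shows this is the equicorrelated one (Sun and Ye, 2021).

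A third order draws a new random permutation for each pass. It is widely used (Hsieh et al., 2008), since it leaves no coordinate unvisited and in experiments is typically at least as fast as independent sampling. Explaining this has been a recognized problem (Wright, 2015; Lee and Wright, 2019; Sun and Ye, 2021). The obstacle is that, partway through a pass, the current iterate depends on the set of coordinates still to be visited. To our knowledge, bounds comparable to those for independent sampling were available only for special families of quadratics. The general bounds lose a power of $p$ in the worst case.

In this paper we resolve the problem up to constants and a logarithmic term, and we identify a limit to what is true. We prove that (1)~shuffling has the rates of independent sampling for every smooth convex function, (2)~the same holds, apart from an additive logarithm, for least squares with any separable convex penalty, and (3)~it fails by a polynomial factor once a general smooth loss is combined with separable constraints. In particular, the factor $p^2$ that multicollinearity can cost the cyclic algorithm is removed by shuffling, for every lasso problem.

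Coordinate descent is itself the zero-variance limit of a Gibbs sampler, and the same question about orders arises there (Roberts and Sahu, 1997; Diaconis, 2013). Our first result holds in Hilbert space. It therefore shows that the random-permutation and random-scan Gibbs samplers are equivalent in $L^2$, with no assumption on the target.

\section{Methodology}

\subsection{The Lasso and Coordinatewise Updates}

Let $y\in\R^n$, and let $X$ be an $n\times p$ matrix whose columns have unit length. For $\lambda>0$ the lasso minimizes
\begin{equation}\label{lasso}
F(\beta)=\tfrac12\|y-X\beta\|^2+\lambda\|\beta\|_1 .
\end{equation}
We allow $p>n$, and we do not assume that the minimizer is unique.

It is useful to work more generally. Let $H=H_1\oplus\dots\oplus H_p$ be an orthogonal sum of real Hilbert spaces, which we call coordinates, and let
\[
F(\beta)=f(\beta)+\sum_{j=1}^p g_j(\beta_j).
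\]
Each $g_j$ is closed, proper and convex. The function $f$ is convex and differentiable, and
\begin{equation}\label{smooth}
f(\beta+u)\le f(\beta)+\ip{\nabla f(\beta)}{u}+\tfrac12\|u\|^2
\qquad\text{for all }\beta\in H,\ j\le p,\ u\in H_j .
\end{equation}
Condition \eqref{smooth} concerns one coordinate at a time. Coordinatewise Lipschitz constants other than $1$ are absorbed into the norms of the $H_j$. An \emph{update} of coordinate $j$ replaces $\beta$ by $\beta+\delta_j$, where
\begin{equation}\label{update}
\delta_j=\argmin_{u\in H_j}\left\{\ip{\nabla f(\beta)}{u}+\tfrac12\|u\|^2+g_j(\beta_j+u)\right\}.
\end{equation}
An update never increases $F$. For \eqref{lasso} it is the usual soft-thresholding step, which minimizes $F$ exactly in $\beta_j$.

\subsection{The Shuffled Coordinate Descent Algorithm}

A \emph{pass} draws a uniformly random permutation of $\{1,\dots,p\}$ and updates the coordinates in that order. We write $\beta^+$ for the outcome of a pass started at a fixed $\beta$ with $F(\beta)<\infty$, and
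\[
G=F(\beta)-\E F(\beta^+)
\]
for the expected gain. The algorithm repeats passes with independent permutations, producing $\beta^{(0)},\beta^{(1)},\dots$. It has no tuning parameters.

\subsection{Alternative Representations}

\subsubsection{Random Clocks}

Let $T_1,\dots,T_p$ be independent and uniform on $(0,1)$, and update coordinate $j$ at time $T_j$. This generates a pass. Let $\beta(t)$ be the state at time $t$, and let $U(t)=\{j:T_j>t\}$ be the set of unvisited coordinates. The following is the usual formula for a piecewise deterministic process.

\begin{lem}\label{lem:clock}
Let $Z(t)$ be a finite-dimensional process adapted to the clocks and continuously differentiable between clock times. Suppose that $Z$ jumps by $J_j(T_j)$ at time $T_j$, where $J_j$ is predictable, and that $Z$, $\dot Z$ and the $J_j$ are bounded on compact subintervals of $[0,1)$. If $\varphi$ is continuously differentiable, then $\E\varphi(Z(t))$ is locally absolutely continuous on $[0,1)$, with derivative
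\[
\E\bigg[\ip{\nabla\varphi(Z)}{\dot Z}+\frac1{1-t}\sum_{j\in U(t)}\{\varphi(Z+J_j)-\varphi(Z)\}\bigg].
\]
\end{lem}

\begin{proof}
Write $\varphi(Z(t))-\varphi(Z(0))$ as the integral of its derivative plus the sum of its at most $p$ jumps. Then use that $1\{T_j\le t\}-\int_0^t1\{T_j>s\}(1-s)^{-1}ds$ is a martingale.
\end{proof}

\subsubsection{Residual Form}

We call $F$ a \emph{penalized least squares objective} if the $H_j$ are finite-dimensional and
\[
f(\beta)=\tfrac12\|y-X\beta\|^2,\qquad X\beta=\sum_jX_j\beta_j,\qquad \|X_j\|_{\rm op}\le1 .
\]
Fix the starting point $\beta$ of a pass, and put $h_j(u)=g_j(\beta_j+u)-g_j(\beta_j)$. For $r\in\R^n$ define
\begin{equation}\label{psi}
\Psi_j(r)=\max_{u\in H_j}\left\{\ip{r}{X_ju}-\tfrac12\|u\|^2-h_j(u)\right\},
\end{equation}
and let $\delta_j(r)$ be the maximizer. Coordinate $j$ still has its starting value when its turn comes. Its update therefore acts on the residual by the map $r\mapsto r-X_j\delta_j(r)$, and this map does not depend on the order of the pass.

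\begin{lem}\label{lem:resid}
For all $r,r'\in\R^n$:
\begin{enumerate}
\item[(i)] an update of coordinate $j$ at residual $r$ decreases $F$ by at least $\Psi_j(r)$, and $\Psi_j(r)\ge\frac12\|\delta_j(r)\|^2$;
\item[(ii)] the map $r\mapsto r-X_j\delta_j(r)$ is nonexpansive;
\item[(iii)] $\|r-X_j\delta_j(r)-r'\|^2\le\|r-r'\|^2+2\Psi_j(r')$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\delta=\delta_j(r)$ and $\delta'=\delta_j(r')$. The decrease of $F$ is $\ip{r}{X_j\delta}-\frac12\|X_j\delta\|^2-h_j(\delta)\ge\Psi_j(r)$. The function maximized in \eqref{psi} is $1$-strongly concave and vanishes at $0$. This proves (i).

Proximal maps are firmly nonexpansive, so $\|\delta-\delta'\|^2\le\ip{r-r'}{X_j(\delta-\delta')}$. Expanding $\|r-r'-X_j(\delta-\delta')\|^2$ gives (ii).

Taking $u=\delta$ in the definition of $\Psi_j(r')$ gives $\ip{r'-r}{X_j\delta}\le\Psi_j(r')-\Psi_j(r)$. The left side of (iii) is therefore at most $\|r-r'\|^2+2\Psi_j(r')-2\Psi_j(r)+\|\delta\|^2$, and (i) finishes the proof.
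\end{proof}

\section{Convergence Analysis}

We begin with smooth objectives. Convexity bounds the gap between $f(\beta(t))$ and the value at any other point in terms of the whole gradient, but the rest of the pass can use only the unvisited coordinates. We therefore construct a comparison point that differs from $\beta(t)$ only on $U(t)$. It moves as a martingale whose jumps change one coordinate at a time, so \eqref{smooth} controls its expected value.

\begin{thm}\label{thm:smooth}
Suppose $g_j=0$ for all $j$. Then for all $\beta,z\in H$,
\[
\E f(\beta^+)\le\tfrac12f(\beta)+\tfrac12\left\{f(z)+\tfrac12\|z-\beta\|^2\right\}.
\]
\end{thm}

\begin{proof}
Let $\delta(t)\in H$ have components $-\nabla_jf(\beta(t))$ for $j\in U(t)$, and $0$ otherwise. Define $v(t)\in H$ as follows. Put $v(0)=z-\beta$. Between clock times let
\[
\dot v=\frac{v-\delta}{1-t},
\]
and at time $T_j$ reset $v_j$ to $0$. Then $v(t)$ is supported on $U(t)$. The comparison point is
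\[
Y(t)=\beta(t)+v(t).
\]
It starts at $z$, and at time $T_j$ it jumps by $\delta_j-v_j\in H_j$.

The process $\beta(t)$ takes finitely many values. Hence all these processes lie in a fixed finite-dimensional subspace, on which the convex differentiable function $f$ is continuously differentiable. They are bounded on compact subintervals of $[0,1)$, so Lemma~\ref{lem:clock} applies. Let $V(t)=\E\|v(t)\|^2$. Using \eqref{smooth}, we obtain
\begin{align*}
(1-t)\frac{d}{dt}\E f(\beta(t))&\le-\tfrac12\E\|\delta\|^2,\\
(1-t)\frac{d}{dt}\E f(Y)&=\E\Big[\ip{\nabla f(Y)}{v-\delta}+\sum_{j\in U}\{f(Y+\delta_j-v_j)-f(Y)\}\Big]\le\tfrac12\E\|v-\delta\|^2,\\
(1-t)V'&=\E\big[2\ip{v}{v-\delta}-\|v\|^2\big]=\E\|v-\delta\|^2-\E\|\delta\|^2 .
\end{align*}
It follows that $\E f(\beta(t))+\E f(Y(t))-V(t)/2$ is nonincreasing. Its initial value is
\[
c=f(\beta)+f(z)-V(0)/2 .
\]

Because $v$ is supported on $U$, convexity gives $f(Y)\ge f(\beta(t))-\ip{\delta}{v}$. The formula for $V'$ gives $2\E\ip{\delta}{v}=V-(1-t)V'$. Finally, $f(\beta^+)\le f(\beta(t))$. Combining these facts, for almost every $t$,
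\[
2\E f(\beta^+)-V+\tfrac12(1-t)V'\le c .
\]
Multiplication by $2(1-t)$ turns this into
\[
4(1-t)\E f(\beta^+)+\big\{(1-t)^2V\big\}'\le2(1-t)c .
\]
Integrate over $[0,t_0]$, discard $(1-t_0)^2V(t_0)\ge0$, and let $t_0\to1$. The result is $2\E f(\beta^+)-V(0)\le c$. Since $V(0)=\|z-\beta\|^2$, this is the assertion.
\end{proof}

\begin{rem}
Minimizing over $z$ shows that a pass gains at least half as much as an exact proximal point step. If $f$ is $\mu$-strongly convex with minimizer $\beta^*$, the choice $z=\beta+\frac{\mu}{1+\mu}(\beta^*-\beta)$ gives
\[
\E f(\beta^+)-f(\beta^*)\le\Big(1-\frac{\mu}{2+2\mu}\Big)\{f(\beta)-f(\beta^*)\}.
\]
\end{rem}

This argument does not extend to the lasso. The comparison point moves the unvisited coordinates \emph{against} their proposed steps, which can be very costly at a kink of the penalty. We use the residual form instead. The main step is to show that the residual $r(t)=y-X\beta(t)$ cannot travel far during a pass that gains little.

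\begin{lem}\label{lem:travel}
For a penalized least squares objective, let $\omega(t)=(\E\|r(t)-r(0)\|^2)^{1/2}$. Let $\nu$ be the probability measure $dt/(t\log2)$ on $[1/2,1]$. Then
\[
\Big(\int\omega\,d\nu\Big)^2\le8\,G\log(ep).
\]
\end{lem}

\begin{proof}
See Supplemental Section~A.
\end{proof}

\begin{thm}\label{thm:lasso}
Let $F$ be a penalized least squares objective, such as \eqref{lasso}. For any $z$ with $D=F(\beta)-F(z)>0$,
\[
F(\beta)-\E F(\beta^+)\ge\frac{D^2}{16\,\{\|z-\beta\|^2+D\log(ep)\}} .
\]
\end{thm}

\begin{proof}
See Supplemental Section~A.
\end{proof}

The inner products between different columns of $X$ do not appear in this bound.

\section{Properties of the Shuffled Algorithm}

\subsection{Connections to Other Methods}

\subsubsection{Cyclic and Independently Sampled Coordinate Descent}

Bounds valid for every order, such as those of Beck and Tetruashvili (2013), apply to shuffling but involve the global smoothness constant. For least squares this is the largest eigenvalue $\Lambda$ of $X^TX$, which can be as large as $p$. Two general analyses exploit the randomness for quadratics. Oswald and Zhou (2017) obtain the contraction factor $1-\mu/(1+\Lambda)^2$ per pass. Sun, Luo and Ye (2020) obtain a rate of order $\mu/p$ for the mean of the iterates.

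Sharp results for structured quadratics are due to Lee and Wright (2019), Wright and Lee (2020), G\"urb\"uzbalaban et al.\ (2020) and Kim, Lee and Yun (2025). The last authors conjecture that shuffling is faster than independent sampling on every positive definite quadratic. Theorem~\ref{thm:smooth} gives the classical guarantee for independent sampling up to a constant, and does not need $f$ to be quadratic. It does not decide their exact conjecture. A general route to such comparisons was proposed by Recht and R\'e (2012), through a matrix inequality that was later disproved (Lai and Lim, 2020; De Sa, 2020).

Several ingredients of our proofs have precedents. The cancellation of first-order terms under random single-coordinate moves underlies Nesterov (2012) and Richt\'arik and Tak\'a\v{c} (2016). The residual form reflects the equivalence between coordinate descent and Dykstra's algorithm (Tibshirani, 2017). Coupling two permutations through nonexpansive updates is the method used by Nagaraj, Jain and Netrapalli (2019) for stochastic gradient descent. We are not aware of an earlier use of the comparison process in Theorem~\ref{thm:smooth}.

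\subsubsection{Gibbs Sampling}

A fixed scan order can change the convergence of a Gibbs sampler by polynomial factors (He et al., 2016). General comparisons between fixed and random scans accordingly lose powers of $p$ (Gaitonde and Mossel, 2024; Chlebicka et al., 2025). For shuffled scans the loss is a constant.

Let $\Pi_1,\dots,\Pi_p$ be orthogonal projections on a real Hilbert space, and let $Q$ be their product in a uniformly random order. Put
\[
K=\E Q,\qquad A=\sum_{j=1}^p(I-\Pi_j),\qquad B=A(I+A)^{-1}.
\]
The operator $K$ is self-adjoint, because the reverse of a uniform permutation is uniform.

\begin{thm}\label{thm:gibbs}
$\E\,Q^*Q\preceq I-\frac12B$, and $\frac14B\preceq I-K\preceq4B$.
\end{thm}

\begin{proof}
Fix $h$. Let $H_j=\ker\Pi_j$, let $Mu=\sum_ju_j$ for $u\in\bigoplus_jH_j$, and let $f(u)=\frac12\|h-Mu\|^2$. Then \eqref{smooth} holds and $MM^*=A$. An update of coordinate $j$ applies $\Pi_j$ to the residual. The ridge regression formula gives
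\[
\min_z\left\{f(z)+\tfrac12\|z\|^2\right\}=\tfrac12\ip{h}{(I+A)^{-1}h}.
\]
Theorem~\ref{thm:smooth}, started at $0$, now gives the first inequality. The second follows from $2\ip{h}{Qh}\le\|h\|^2+\|Qh\|^2$.

For the last inequality we argue as in the quantum union bound of Gao (2015). Fix the order, and let $w_j\in\ker\Pi_j$ be the vector subtracted when $\Pi_j$ is applied. Then
\[
h-Qh=\sum_jw_j,\qquad\sum_j\|w_j\|^2=\|h\|^2-\|Qh\|^2\le2\ip{h}{h-Qh}.
\]
Since $\ip{h}{w_j}=\ip{(I-\Pi_j)h}{w_j}$, the Cauchy--Schwarz inequality gives $\ip{h}{h-Qh}\le2\ip{h}{Ah}$. The nonnegative quadratic form $\mathcal E(h)=\ip{h}{(I-K)h}$ is thus at most $2\ip{h}{Ah}$, and it is also at most $2\|h\|^2$. With $h'=(I+A)^{-1}h$ we have $h=h'+Ah'$, so
\[
\mathcal E(h)\le2\mathcal E(h')+2\mathcal E(Ah')\le4\ip{h'}{Ah'}+4\|Ah'\|^2=4\ip{h}{Bh}.\qedhere
\]
\end{proof}

Now let $\pi$ be any probability distribution on a product of $p$ spaces. On the space $L^2_0(\pi)$ of mean-zero functions, let $\Pi_j$ be conditional expectation given all coordinates but the $j$th. One step of the random-scan Gibbs sampler is $I-A/p$. Its spectral gap is $\gamma/p$, where $\gamma$ is the bottom of the spectrum of $A$. One pass of the shuffled sampler is $K$, and its spectral gap $\gamma_{\rm sh}$ is the bottom of the spectrum of $I-K$. Theorem~\ref{thm:gibbs} gives
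\begin{equation}\label{gaps}
\frac14\Big(1+\frac1\gamma\Big)\le\frac1{\gamma_{\rm sh}}\le4\Big(1+\frac1\gamma\Big).
\end{equation}
A nonconstant function of one coordinate shows that $\gamma\le1$. The two relaxation times, measured in passes, therefore agree up to a universal factor. Since $\|Kh\|^2\le\E\|Qh\|^2$, each pass also multiplies the $\chi^2$ divergence from $\pi$ by at most $1-\gamma/(2+2\gamma)$.

\subsection{Computational Complexity}

Suppose that $F$ attains its minimum $F^*$ on a set $\mathcal S$, and define
\[
e_k=\E F(\beta^{(k)})-F^*,\qquad R=\sup\{\dist(\beta,\mathcal S):F(\beta)\le F(\beta^{(0)})\}.
\]

\begin{thm}\label{thm:rates}
Let $(c,\ell)=(4,1)$ if all $g_j=0$. Let $(c,\ell)=(16,\log(ep))$ if $F$ is a penalized least squares objective.
\begin{enumerate}
\item[(i)] If $0<\varepsilon<e_0$, then $e_k\le\varepsilon$ whenever $k\ge c\,\{R^2/\varepsilon+\ell\log(e_0/\varepsilon)\}$.
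\item[(ii)] If $F(\beta)-F^*\ge\frac\mu2\dist(\beta,\mathcal S)^2$ whenever $F(\beta)\le F(\beta^{(0)})$, then
\[
e_k\le e_0\exp\Big\{-\frac{k}{c\,(2/\mu+\ell)}\Big\}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $D=F(\beta)-F^*>0$, and let $\beta+d$ be the point of $\mathcal S$ nearest to $\beta$. In both cases
\[
G\ge\frac{D^2}{c\,(\|d\|^2+\ell D)} .
\]
In the second case this is Theorem~\ref{thm:lasso}. In the first, apply Theorem~\ref{thm:smooth} with $z=\beta+\theta d$ and $\theta=D/(D+\|d\|^2)$. This gives $G\ge\frac12(\theta D-\frac12\theta^2\|d\|^2)\ge\theta D/4$. Part (ii) follows from $\|d\|^2\le2D/\mu$.

For (i), assume $R<\infty$. The function $x\mapsto x^2/(R^2+\ell x)$ is convex on $(0,\infty)$, so Jensen's inequality gives
\[
e_k-e_{k+1}\ge\frac{e_k^2}{c\,(R^2+\ell e_k)}.
\]
The function $\Phi(x)=R^2/x-\ell\log x$ is convex and decreasing, with $-\Phi'(x)=(R^2+\ell x)/x^2$. Hence $\Phi(e_{k+1})-\Phi(e_k)\ge1/c$ as long as $e_{k+1}>0$. If $e_k>\varepsilon$, it follows that $k/c<\Phi(\varepsilon)-\Phi(e_0)\le R^2/\varepsilon+\ell\log(e_0/\varepsilon)$.
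\end{proof}

The terms $R^2/\varepsilon$ and $1/\mu$ are those in the classical bounds for independent sampling (Nesterov, 2012; Richt\'arik and Tak\'a\v{c}, 2014).

For the lasso started at $0$, every point of the level set satisfies $\lambda\|\beta\|_1\le\|y\|^2/2$, so $R\le\|y\|^2/\lambda$. For every design, expected error at most $\varepsilon<\|y\|^2/2$ is therefore reached once the number of passes is at least
\[
\frac{16\|y\|^4}{\lambda^2\varepsilon}+16\log(ep)\log\frac{\|y\|^2}{2\varepsilon}.
\]
Each pass costs $O(np)$ operations. If $X$ has full column rank, part (ii) also applies, with $\mu$ the smallest eigenvalue of $X^TX$.

\subsection{Other Penalties and Other Losses}

Theorem~\ref{thm:lasso} allows arbitrary convex $g_j$ and arbitrary blocks. It covers the elastic net, the group lasso, nonnegative least squares and the dual of the linear support vector machine without intercept.

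It is natural to expect a common generalization of Theorems~\ref{thm:smooth} and~\ref{thm:lasso} to all objectives $f+\sum_jg_j$, because the theory of independent sampling covers that class. The next result shows that there is none.

\begin{thm}\label{thm:counter}
Let $q$ be a positive multiple of $8$, and let $p=4q^5(q+1)$. Let every $g_j$ be the indicator of the constraint $0\le\beta_j\le1$. There are a convex differentiable $f$ on $\R^p$ and a multiple of the Euclidean norm, satisfying \eqref{smooth}, with the following property. From $\beta^{(0)}=0$ we have $e_0\le3$ and $R^2\le16$, and yet with probability at least $1-q^6e^{-q^4/2}$,
\[
F(\beta^{(k)})-F^*\ge\tfrac14\qquad\text{for all }k\le q/8 .
\]
\end{thm}

\begin{proof}
See Supplemental Section~A.
\end{proof}

For comparison, Lu and Xiao (2015) show that after $kp$ independently sampled updates \eqref{update}, the expected error is at most $(R^2/2+e_0)/(k+1)$. Here that bound is at most $11/(k+1)$. Independent sampling thus reaches expected error $1/8$ in a bounded number of passes, whereas shuffling needs at least of order $p^{1/6}$.

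In the example, a new group of coordinates moves during each pass and blocks the important ones. The blockage can be cleared only by revisiting that group, which a permutation forbids until the next pass.

\section{Applications}

\subsection{Equicorrelated Designs}

Suppose $X^TX=(1-\rho)I+\rho\mathbf 1\mathbf 1^T$ with $0\le\rho<1$. This is the population version of the simulation design of Rajaratnam et al.\ (2016). By Theorem~\ref{thm:rates}, for every $y$, $\lambda$ and starting point, the expected error falls by a factor $e$ within
\[
\left\lceil\frac{32}{1-\rho}+16\log(ep)\right\rceil
\]
shuffled passes.

For least squares with this matrix and $\rho$ close to $1$, the cyclic order needs of order $p^2/(1-\rho)$ passes for such a reduction in the worst case (Sun and Ye, 2021). That lower bound carries over to lasso problems whose solution has no zero coefficient. Near such a solution $F$ is a quadratic with Hessian $X^TX$, and the iterates stay nearby if the initial error is scaled to be small. In this dense and highly correlated setting, the factor $p^2$ is due to the cyclic order.

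\subsection{The Bayesian Lasso}

With known variance $\sigma^2$, the Bayesian lasso posterior is $\pi(\beta)\propto\exp\{-F(\beta)/\sigma^2\}$, with $F$ as in \eqref{lasso}. Its one-dimensional conditionals are mixtures of two truncated normals, which gives the coordinatewise Gibbs sampler of Hans (2009). As $\sigma\to0$, each conditional draw tends to the update \eqref{update}.

We use the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (Bizeul, Klartag and Lehec, 2026). It states that there is a universal constant $C_0$ such that every log-concave density $\pi$ on $\R^p$ satisfies
\begin{equation}\label{kls}
\Var_\pi\varphi\le C_0\,\|\Cov_\pi\|_{\rm op}\,\E_\pi\|\nabla\varphi\|^2
\end{equation}
for smooth $\varphi$. Balasubramanian and Kasiviswanathan (2026) give $C_0=25$. Only the upper bound in the next theorem relies on \eqref{kls}.

\begin{thm}\label{thm:bayes}
Let $\kappa=\|\Cov_\pi\|_{\rm op}/\sigma^2$. For every $X$ with unit columns, every $y$, and all $\lambda,\sigma>0$, the shuffled coordinatewise Gibbs sampler for the Bayesian lasso satisfies
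\[
\frac{1+\kappa}{4}\le\frac1{\gamma_{\rm sh}}\le8+4C_0\kappa .
\]
\end{thm}

\begin{proof}
See Supplemental Section~A.
\end{proof}

The quantity $\kappa$ is the largest posterior variance of a unit linear combination of the coefficients, in units of $\sigma^2$. It is a variance inflation factor, and it is finite even when $p>n$. If $X$ has full column rank, the Brascamp--Lieb inequality gives $\kappa\le1/\mu$ for every $\sigma$, in agreement with the rate of the optimization algorithm.

Related bounds for the random scan are given by Ascolani, Lavenant and Zanella (2024), Kook and Vempala (2026), and L\"orler and Oberd\"orster (2026). Our proof bounds the random-scan gap by a standard duality argument based on Bochner's formula, and then applies \eqref{gaps}.

\section{Conclusion}

Shuffling gives coordinate descent the classical guarantees of independent sampling for smooth convex functions and, up to an additive logarithm, for the lasso and its relatives. It does not do so for general composite objectives. For Gibbs samplers, the two orders are equivalent in $L^2$ for every target.

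We have not found the sharp constants, and we do not know whether the logarithm in Theorem~\ref{thm:rates} can be removed. Our sublinear bound uses the radius of a level set, whereas for independent sampling the initial distance suffices (Lu and Xiao, 2015). The results are theoretical and make no claim about running times relative to SLOG.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Ascolani, F., Lavenant, H. and Zanella, G. (2024). Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.

Balasubramanian, K. and Kasiviswanathan, S. (2026). A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

Beck, A. and Tetruashvili, L. (2013). On the convergence of block coordinate descent type methods. \emph{SIAM J. Optim.} 23.

Bizeul, P., Klartag, B. and Lehec, J. (2026). Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

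Chlebicka, I., {\L}atuszy\'nski, K. and Miasojedow, B. (2025). Solidarity of Gibbs samplers: the spectral gap. \emph{Ann. Appl. Probab.} 35.

Cordero-Erausquin, D., Fradelizi, M. and Maurey, B. (2004). The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.} 214.

De Sa, C. (2020). Random reshuffling is not always better. \emph{NeurIPS}.

Diaconis, P. (2013). Some things we've learned (about Markov chain Monte Carlo). \emph{Bernoulli} 19.

Friedman, J., Hastie, T., H\"ofling, H. and Tibshirani, R. (2007). Pathwise coordinate optimization. \emph{Ann. Appl. Stat.} 1.

Gaitonde, J. and Mossel, E. (2024). Comparison theorems for the mixing times of systematic and random scan dynamics. arXiv preprint.

Gao, J. (2015). Quantum union bounds for sequential projective measurements. \emph{Phys. Rev. A} 92.

G\"urb\"uzbalaban, M., Ozdaglar, A., Vanli, N. D. and Wright, S. J. (2020). Randomness and permutations in coordinate descent methods. \emph{Math. Program.} 181.

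Hans, C. (2009). Bayesian lasso regression. \emph{Biometrika} 96.

He, B., De Sa, C., Mitliagkas, I. and R\'e, C. (2016). Scan order in Gibbs sampling: models in which it matters and bounds on how much. \emph{NeurIPS}.

Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58.

Hsieh, C.-J., Chang, K.-W., Lin, C.-J., Keerthi, S. S. and Sundararajan, S. (2008). A dual coordinate descent method for large-scale linear SVM. \emph{ICML}.

Kim, D., Lee, J. and Yun, C. (2025). Provable benefit of random permutations over uniform sampling in stochastic coordinate descent. \emph{ICML}.

Kook, Y. and Vempala, S. S. (2026). Spectral gaps of hit-and-run and coordinate hit-and-run. arXiv:2608.16878.

Lai, Z. and Lim, L.-H. (2020). Recht--R\'e noncommutative arithmetic-geometric mean conjecture is false. \emph{ICML}.

Lee, C.-P. and Wright, S. J. (2019). Random permutations fix a worst case for cyclic coordinate descent. \emph{IMA J. Numer. Anal.} 39.

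L\"orler, F. and Oberd\"orster, S. (2026). Quantitative convergence of hit-and-run beyond log-concavity via variational hypocoercivity. arXiv:2611.30691.

Lu, Z. and Xiao, L. (2015). On the complexity analysis of randomized block-coordinate descent methods. \emph{Math. Program.} 152.

Nagaraj, D., Jain, P. and Netrapalli, P. (2019). SGD without replacement: sharper rates for general smooth convex functions. \emph{ICML}.

Nesterov, Y. (2012). Efficiency of coordinate descent methods on huge-scale optimization problems. \emph{SIAM J. Optim.} 22.

Oswald, P. and Zhou, W. (2017). Random reordering in SOR-type methods. \emph{Numer. Math.} 135.

Park, T. and Casella, G. (2008). The Bayesian lasso. \emph{J. Amer. Statist. Assoc.} 103.

Rajaratnam, B., Roberts, S., Sparks, D. and Dalal, O. (2016). Lasso regression: estimation and shrinkage via the limit of Gibbs sampling. \emph{J. R. Stat. Soc. B} 78. arXiv:1401.2480.

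Recht, B. and R\'e, C. (2012). Toward a noncommutative arithmetic-geometric mean inequality: conjectures, case-studies, and consequences. \emph{COLT}.

Richt\'arik, P. and Tak\'a\v{c}, M. (2014). Iteration complexity of randomized block-coordinate descent methods for minimizing a composite function. \emph{Math. Program.} 144.

Richt\'arik, P. and Tak\'a\v{c}, M. (2016). Parallel coordinate descent methods for big data optimization. \emph{Math. Program.} 156.

Roberts, G. O. and Sahu, S. K. (1997). Updating schemes, correlation structure, blocking and parameterization for the Gibbs sampler. \emph{J. R. Stat. Soc. B} 59.

Sun, R., Luo, Z.-Q. and Ye, Y. (2020). On the efficiency of random permutation for ADMM and coordinate descent. \emph{Math. Oper. Res.} 45.

Sun, R. and Ye, Y. (2021). Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version. \emph{Math. Program.} 185.

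Tibshirani, R. (1996). Regression shrinkage and selection via the lasso. \emph{J. R. Stat. Soc. B} 58.

Tibshirani, R. J. (2017). Dykstra's algorithm, ADMM, and coordinate descent: connections, insights, and extensions. \emph{NeurIPS}.

Wright, S. J. (2015). Coordinate descent algorithms. \emph{Math. Program.} 151.

Wright, S. J. and Lee, C.-P. (2020). Analyzing random permutations for cyclic coordinate descent. \emph{Math. Comp.} 89.
\par\endgroup

\appendix
\section*{Supplemental Section}
\section{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:travel}]
Let $r^j(t)$ be the residual in the pass that uses the same clocks but skips coordinate $j$. The path $r^j$ is independent of $T_j$, and it agrees with $r$ before time $T_j$. The step taken in coordinate $j$ is therefore $\Delta_j=\delta_j(r^j(T_j))$. Define
\[
a(t)=\sum_{j=1}^p\E\,\Psi_j(r^j(t))\ge0 .
\]
By Lemma~\ref{lem:resid}(i), the pass decreases $F$ by at least $\sum_j\Psi_j(r^j(T_j))$. Its first update, whose index is uniform, decreases $F$ by at least $a(0)/p$ on average. Hence
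\begin{equation}\label{budget}
\int_0^1a(t)\,dt\le G,\qquad\sum_j\E\|\Delta_j\|^2\le2G,\qquad a(0)\le pG .
\end{equation}

Fix $s<t$, and apply Lemma~\ref{lem:resid}(iii) with $r'=r(s)$ to each update in $(s,t]$. This gives
\[
\|r(t)-r(s)\|^2\le2\sum_j1\{s<T_j\le t\}\,\Psi_j(r(s)).
\]
On the event $T_j>s$ we have $r(s)=r^j(s)$, which is independent of $T_j$. Therefore
\[
\E\|r(t)-r(s)\|^2\le2(t-s)\,a(s).
\]
This has two consequences. First, $\omega(t)^2\le2t\,a(0)\le2G$ for $t\le1/p$. Second, Minkowski's inequality gives $\omega(2s)-\omega(s)\le\{2s\,a(s)\}^{1/2}$ for $s\le1/2$.

Integrate the second inequality against $ds/s$ over $[1/(2p),1/2]$. The left side telescopes, and the Cauchy--Schwarz inequality bounds the right side:
\[
\int_{1/2}^1\omega(s)\frac{ds}s-\int_{1/(2p)}^{1/p}\omega(s)\frac{ds}s\le\int_{1/(2p)}^{1/2}\Big\{\frac{2a(s)}s\Big\}^{1/2}ds\le(2G\log p)^{1/2}.
\]
Thus $\int\omega\,d\nu\le(2G)^{1/2}\{1+(\log p)^{1/2}/\log2\}$. The square of the right side is at most
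\[
2G\,\{1+(\log2)^{-2}\}(1+\log p)\le8\,G\log(ep).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lasso}]
We keep the notation of the preceding proof. Put $d=z-\beta$ and $\ell=\log(ep)$, and let $\theta\in[0,1]$.

The paths $r$ and $r^j$ agree before $T_j$ and differ by $X_j\Delta_j$ at $T_j$. Afterwards they are subjected to the same nonexpansive maps, by Lemma~\ref{lem:resid}(ii). So
\[
\|r(t)-r^j(t)\|\le\|\Delta_j\|\qquad\text{for all }t .
\]
Take $u=\theta d_j$ in \eqref{psi}. Convexity gives $h_j(\theta d_j)\le\theta h_j(d_j)$, and hence
\begin{align*}
\Psi_j(r^j(t))&\ge\theta\ip{r(t)}{X_jd_j}-\theta\|\Delta_j\|\|d_j\|-\tfrac12\theta^2\|d_j\|^2-\theta h_j(d_j)\\
&\ge\theta\{\ip{r(t)}{X_jd_j}-h_j(d_j)\}-\tfrac12\|\Delta_j\|^2-\theta^2\|d_j\|^2 .
\end{align*}
Expanding the square in $F(z)$ shows that
\[
\ip{r(0)}{Xd}-\sum_jh_j(d_j)=D+\tfrac12\|Xd\|^2 .
\]
Sum the previous inequality over $j$, take expectations and use \eqref{budget}. We obtain
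\[
a(t)\ge\theta\left\{D+\tfrac12\|Xd\|^2-\omega(t)\|Xd\|\right\}-G-\theta^2\|d\|^2 .
\]

Now integrate against $\nu$. Its density is at most $2/\log2<3$, so the left side is at most $3G$. With $\bar\omega=\int\omega\,d\nu$, Lemma~\ref{lem:travel} gives
\[
\tfrac12\|Xd\|^2-\bar\omega\|Xd\|\ge-\tfrac12\bar\omega^2\ge-4\ell G .
\]
It follows that
\[
4(1+\theta\ell)\,G\ge\theta D-\theta^2\|d\|^2 .
\]
Choose $\theta=D/(D+2\|d\|^2)$. The right side is then at least $\theta D/2$. Since $\ell\ge1$,
\[
G\ge\frac{D}{8(\theta^{-1}+\ell)}=\frac{D^2}{8\{2\|d\|^2+(1+\ell)D\}}\ge\frac{D^2}{16(\|d\|^2+\ell D)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\emph{Construction.} Put $w=4q^4$, $m=qw$ and $b=q^2$. Split the $p=(q+1)m$ coordinates into sets $J,I_1,\dots,I_q$ of size $m$, and write
\[
S=\sum_{j\in J}\beta_j,\qquad N_k=\sum_{i\in I_k}\beta_i .
\]
Let $\eta$ be the convex function with $\eta(0)=0$ and $\eta'(t)=\min(t_+,1)$. Define
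\[
\tilde f(\beta)=-S+\sum_{k=1}^q\left\{-N_k+\frac{(S+bN_k-m)_+^2}{2b^2}+\eta\Big(N_k+\frac{kw-S}{q}\Big)\right\}.
\]
This function is convex and differentiable. Along a coordinate in $I_k$ its derivative is $2$-Lipschitz. Along a coordinate in $J$ the Lipschitz constant is at most $q/b^2+1/q\le2$. So $f=\tilde f/m$ satisfies \eqref{smooth} for the norm $\|u\|^2=(2/m)\sum_ju_j^2$. The update \eqref{update} projects $\beta_j-\frac12\partial_j\tilde f(\beta)$ onto $[0,1]$.

\emph{Size of the problem.} We have $\tilde f(0)\le\sum_kkw/q\le m$, and $\tilde f=-m$ at the indicator vector of $J$. For feasible $\beta$, the $k$th expression in braces is at least $-N_k+\frac12(N_k-m/b)_+^2$. This in turn is at least $-m/b-\frac12$, and also at least $N_k-2m/b-2$. Since $qm/b=w\le m/8$ and $q\le m/8$, we obtain
\begin{equation}\label{size}
\tilde f(\beta)\ge-S-\frac m4,\qquad\tilde f(\beta)\ge-S+\sum_kN_k-\frac m2 .
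\end{equation}
The first bound and $S\le m$ give $e_0\le9/4$. By the second, every point of the initial level set has $\sum_kN_k\le3m$, and hence $\sum_j\beta_j\le4m$. Two such points in $[0,1]^p$ have squared Euclidean distance at most $8m$, so $R^2\le16$.

The first bound also shows that $F(\beta)-F^*\ge1/4$ whenever $S\le m/2$. It therefore suffices to prove that, with the stated probability, $S\le4sw$ throughout the first $s$ passes, for every $s\le q/8$.

\emph{Three properties of the updates.} For $i\in I_k$ and $j\in J$,
\begin{align*}
\partial_i\tilde f&=-1+\frac{(S+bN_k-m)_+}{b}+\eta'\Big(N_k+\frac{kw-S}q\Big),\\
\partial_j\tilde f&\ge-2+\frac{(S+bN_k-m)_+}{b^2}.
\end{align*}
These formulas give the following.
\begin{enumerate}
\item[(a)] If $S\le(k-1)w$, the argument of $\eta'$ is at least $w/q\ge1$, so no coordinate in $I_k$ can increase.
\item[(b)] Suppose $S\ge(k+1)w$ and $S+bN_k\le m$. Then $N_k\le m/b=w/q$, the argument of $\eta'$ is nonpositive, and $\partial_i\tilde f=-1$. A zero coordinate in $I_k$ moves to $1/2$ when visited.
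\item[(c)] If $S+bN_k\ge m+2b^2$, no coordinate in $J$ can increase.
\end{enumerate}

\emph{A likely event.} Associate $k=4s-3$ with pass $s$. Call the pass \emph{regular} if every run of consecutive updates that contains at least $w$ visits to $J$ contains more than $2w/q$ visits to $I_k$.

Suppose the pass is not regular. Then, among the $2m$ visits to $J\cup I_k$, some $w$ consecutive ones include at most $2w/q\le w/4$ visits to $I_k$. For a given position of these $w$ visits, Hoeffding's (1963) inequality for sampling without replacement bounds the probability by $e^{-w/8}$. So the first $q/8$ passes are all regular, except with probability at most $2m(q/8)e^{-w/8}=q^6e^{-q^4/2}$.

\emph{Induction.} Suppose that pass $s$ is regular, and that $S$ has never exceeded $(k-1)w=4(s-1)w$ before it begins. By (a), all coordinates in $I_k$ are zero at the start of the pass. Each is visited only once, so $N_k$ is nondecreasing during the pass. We show that $S\le(k+3)w=4sw$ throughout.

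Index the states of the pass by the number of updates made. If $S$ never exceeds $(k+2)w$, we are done. Otherwise let $t_1$ be the first state with $S>(k+2)w$, and let $t_0$ be the last earlier state with $S<(k+1)w$. An update raises $S$ by at most $1$, and only visits to $J$ change $S$. Hence
\[
(k+1)w\le S\le(k+2)w+1\qquad\text{at states }t_0+1,\dots,t_1 .
\]
Moreover, updates $t_0+1,\dots,t_1$ include at least $w$ visits to $J$, and the first of these updates is one of them. By regularity they include more than $2w/q$ visits to $I_k$.

If $S+bN_k\le m$ held at all the states $t_0+1,\dots,t_1$, then (b) would give $N_k>w/q=m/b$ at state $t_1$, a contradiction. So $S+bN_k>m$ at one of these states. As $N_k$ is nondecreasing,
\[
bN_k>m-(k+2)w-1
\]
from then until the end of the pass. By (c), after $t_1$ the sum $S$ can increase only from a state with $S<(k+2)w+1+2b^2$. Thus $S\le(k+2)w+2+2b^2\le(k+3)w$ throughout the pass, which completes the induction.
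\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bayes}]
By \eqref{gaps}, it suffices to prove that $\kappa\le1/\gamma\le1+C_0\kappa$.

The conditional density of $\beta_j$ given the other coefficients is a normal density of variance $\sigma^2$ multiplied by a log-concave function. Its variance is at most $\sigma^2$, by the Brascamp--Lieb inequality. Let $\xi$ be a leading unit eigenvector of $\Cov_\pi$, and put $h=\ip{\xi}{\beta-\E\beta}$. Then
\[
\ip{h}{Ah}=\sum_j\xi_j^2\,\E\Var(\beta_j\mid\beta_{-j})\le\sigma^2,\qquad\|h\|^2=\kappa\sigma^2 .
\]
Hence $\gamma\le1/\kappa$.

For the other bound, replace each $|\beta_j|$ in the penalty by $(\beta_j^2+\epsilon^2)^{1/2}$. This changes the density by a factor that tends to $1$ uniformly as $\epsilon\to0$. Variances and expected conditional variances are infima of mean squared errors, so both $\gamma$ and $\kappa$ converge. We may therefore assume that $\pi\propto e^{-W}$ with $W$ smooth and
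\[
\nabla^2W=\sigma^{-2}X^TX+\Gamma(\beta),
\]
where $\Gamma$ is diagonal and nonnegative.

For smooth compactly supported $\varphi$, put
\[
w_j=-\partial_j^2\varphi+\partial_jW\,\partial_j\varphi,\qquad h=\sum_jw_j .
\]
Integration by parts gives $\Pi_jw_j=0$ and $\E\|\nabla\varphi\|^2=\E(\varphi h)$. It also gives Bochner's formula, in one variable and in all variables:
\begin{align*}
\E w_j^2&=\E(\partial_j^2\varphi)^2+\E\{\partial_j^2W\,(\partial_j\varphi)^2\},\\
\E h^2&=\E\|\nabla^2\varphi\|_{\rm HS}^2+\E\ip{\nabla^2W\,\nabla\varphi}{\nabla\varphi}.
\end{align*}
The diagonal entries of $X^TX$ equal $1$, and $X^TX\succeq0$. Comparing the two formulas yields
\[
\sum_j\E w_j^2\le\E h^2+\sigma^{-2}\,\E\|\nabla\varphi\|^2 .
\]
Since $\E h=0$, the identity $\E\|\nabla\varphi\|^2=\E(\varphi h)$, the Cauchy--Schwarz inequality and \eqref{kls} give $\E\|\nabla\varphi\|^2\le C_0\kappa\sigma^2\,\E h^2$. For any $u\in L^2_0(\pi)$ we conclude that
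\[
\ip{u}{h}=\sum_j\ip{(I-\Pi_j)u}{w_j}\le\ip{u}{Au}^{1/2}(1+C_0\kappa)^{1/2}\|h\| .
\]
For a smooth positive log-concave density, the functions $h=-\Delta\varphi+\ip{\nabla W}{\nabla\varphi}$, with $\varphi$ smooth and compactly supported, are dense in $L^2_0(\pi)$ (Cordero-Erausquin, Fradelizi and Maurey, 2004). Letting $h\to u$ gives $\|u\|^2\le(1+C_0\kappa)\ip{u}{Au}$, that is, $1/\gamma\le1+C_0\kappa$.
\end{proof}

\end{document}
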